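\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\NN}{\mathrm{N}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cPi}{{}_{\fc}\Pi_{\fN}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
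\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}

\title{Steinberg symbols of elliptic units and the homology of Bianchi spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the analogue of Sharifi's conjecture over an imaginary quadratic field. Lecouturier, Sharifi, Shih and Wang have constructed an Eisenstein map from the first homology of a Bianchi space to $K_2$ of a ray class field, leaving open whether it is non-zero. We prove that, away from $2$, $3$ and $5$ and up to the smoothing factor inherent in its definition, the image of this map contains the whole tame kernel. For Euclidean fields we deduce an analogue for elliptic units of the conjecture of McCallum and Sharifi.
\end{abstract}

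\section{Introduction}

The tame kernel of a number field is a finite group whose order is governed by a zeta value, but for which explicit generators are rarely known. For cyclotomic fields, modular curves are expected to provide such generators. We show here that Bianchi spaces provide them for the ray class fields of imaginary quadratic fields.

To put this in context, we recall the conjecture, going back to McCallum and Sharifi \cite{MS}, that the plus part of $K_2(\Z[\mu_p])\otimes\Z_p$ is generated by Steinberg symbols of cyclotomic $p$-units. Busuioc \cite{Bu} and Sharifi \cite{Sh11} later assembled such symbols into a map from the homology of $X_1(N)$ to $K_2(\Z[\mu_N])$. Sharifi's conjecture predicts that, on plus parts and away from $2$, this map identifies the Eisenstein quotient of homology with the tame kernel. The results of Fukaya and Kato \cite{FK} in this direction rely on the Galois action on the \'etale cohomology of $X_1(N)$ (see \cite{Sh26} for a recent survey).

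Fukaya, Kato and Sharifi \cite[\S\,4.2]{FKS} proposed that this picture should have a counterpart over an imaginary quadratic field $F$, with Bianchi spaces and elliptic units in place of modular curves and cyclotomic units. No Galois action on homology is available in that setting. Calegari and Venkatesh \cite[Th.~4.5.1]{CV} obtained, under a hypothesis on $F$, a surjection from a subgroup of the homology at prime level onto $K_2(\cO)\otimes\Z[1/6]$, where $\cO$ is the ring of integers of $F$.

A map that is valued in $K_2$ of ray class fields was constructed by Lecouturier, Sharifi, Shih and Wang \cite{LSSW}, following a method of Sharifi and Venkatesh \cite{SV}. To describe it, we fix an ideal $\fN$ of $\cO$ for which $\cO^\times\to(\cO/\fN)^\times$ is injective, write $L=F(\fN)$ for the ray class field, and fix a proper ideal $\fc$ prime to $\fN$. For each prime $p\geq7$ they define a homomorphism
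\[
\cPi\colon H_1(Y_1(\fN),\Z_p)\longrightarrow K_2(\cO'_L)\otimes\Z_p,
\]
where $Y_1(\fN)$ is the Bianchi space of level $\Gamma_1(\fN)$, and $\cO'_L$ is $\cO_L[1/\fN]$ if $\fN$ is a prime power and is $\cO_L$ otherwise. They prove that $\cPi$ is Eisenstein away from $\fN$. They also show that it depends on $\fc$ as if it were $\NN\fc^2-\sigma_\fc$ times a map independent of $\fc$, where $\sigma_\fc$ is the Artin symbol.

The analogue of Sharifi's conjecture requires this last map to be surjective, but even the non-vanishing of $\cPi$ is left open in loc.\ cit. Our main result is the expected surjectivity.

\begin{thmintro}\label{A}
For all $F$, $\fN$ and $\fc$ as above, and every prime $p\geq7$, the image of $\cPi$ contains $(\NN\fc^2-\sigma_\fc)\cdot(K_2(\cO_L)\otimes\Z_p)$.
\end{thmintro}

If $L$ does not contain $\Q(\mu_p)^+$, as is the case if some $p$-adic prime of $F$ does not divide $\fN$, then one can choose $\fc$ with $\sigma_\fc=1$ and $\NN\fc^2\not\equiv1\pmod p$. The image then contains all of $K_2(\cO_L)\otimes\Z_p$, which is the full codomain unless $\fN$ is a power of a prime not above $p$. For general $L$, the same conclusion holds on the component of each mod $p$ character of $\Gal(L/F)$ other than the square of the cyclotomic character. In particular, the orders of these components are lower bounds for the order of the Eisenstein quotient of $H_1(Y_1(\fN),\Z_p)$.

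We make no hypothesis of Vandiver type, and allow $p$ to divide $\NN\fN$, $[L:F]$ and the class number of $F$. We do not, however, prove anything about injectivity on the Eisenstein quotient.

For Euclidean fields we also express the values of $\cPi$ in terms of Steinberg symbols, a matter that is postponed to future work in \cite{LSSW}. This gives the following result.

\begin{thmintro}\label{B}
Let $F=\Q(\sqrt{-d})$ with $d\in\{1,2,3,7,11\}$, and let $p\geq7$. Assume that either
\begin{itemize}
\item[(i)] $\fN$ is prime to $p$, or
\item[(ii)] $p$ splits in $F$ and $\fN$ is a power of a prime $\fp$ above $p$.
\end{itemize}
Then every element of $K_2(\cO_L)\otimes\Z_p$ is a sum of Steinberg symbols of elliptic $\fN$-units of $L$.
\end{thmintro}

In case (ii) these symbols themselves belong to $K_2(\cO_L)\otimes\Z_p$, so that one obtains the direct analogue of the McCallum--Sharifi conjecture for the fields $F(\fp^n)$.

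The article is organised as follows. In \S\,\ref{geom} we construct $\cPi$ in \'etale cohomology and show that its image contains many norms of symbols of elliptic units of higher level. In \S\,\ref{arith} we prove that these norms generate the tame kernel, by extracting from them cup products of the Kolyvagin classes of two different Euler systems. In \S\,\ref{euclid} we derive Theorem~\ref{B}.

We conclude by fixing notation. We set $M_p=M\otimes\Z_p$ for an abelian group $M$, and write all such groups additively. For a number field $K$ and a finite set $\Sigma$ of primes containing those above $p$, we write $G_{K,\Sigma}$ for the Galois group of the maximal extension of $K$ unramified outside $\Sigma$, and set $G_\Sigma=G_{F,\Sigma}$. We write $G_v$ for a decomposition group at $v$, $\Fr_v\in G_v$ for a Frobenius element and $\omega$ for the mod $p$ cyclotomic character.

We use Tate's theorem \cite{Ta} to identify the finite group $K_2(\cO_{K,\Sigma})_p$ with $H^2(G_{K,\Sigma},\Z_p(2))$, and to regard it as a subgroup of $H^2(K,\Z_p(2))$. Symbols, norms and tame symbols then correspond to cup products, corestrictions and residues. We recall that $K_2(\cO_K)_p=K_2(\cO_K[1/p])_p$.

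\section{Periods of the Eisenstein cocycle}\label{geom}

\subsection{Elliptic units}

In this subsection we only assume $p\geq5$. By a \emph{CM curve} we mean an elliptic curve $E$ over $L$, with an action of $\cO$ that induces the inclusion $\cO\subset L$ on the Lie algebra, such that $E[\fN]\subseteq E(L)$.

By the theory of complex multiplication and our hypothesis on $\fN$, every elliptic curve over $\overline\Q$ with such an action has a unique model of this kind. Moreover, $G_L$ acts on the torsion of all CM curves through the same character $\rho\colon G_L\to\widehat\cO^\times$. Thus all $\cO$-linear homomorphisms between CM curves are defined over $L$. For $\fm$ prime to $\fN$, the character $\rho$ induces an isomorphism $\Gal(F(\fN\fm)/L)\cong(\cO/\fm)^\times$.

A \emph{CM surface} is a product of two CM curves, with the diagonal action of $\cO$. By Steinitz's theorem, the quotient of a CM surface by a finite $\cO$-submodule is again a CM surface.

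We call a function, cycle or cohomology class on (an open subset of) an abelian variety \emph{invariant} if, for some positive integer $d$, it is fixed by the trace $[a]_*$ for all integers $a$ prime to $d$. Kato's argument \cite[Prop.~1.3 and \S\,15.4]{Ka} shows that, for each non-zero ideal $\fb$, there is a unique invariant element
\[
\theta_\fb\in L(E)^\times\otimes\Z_p\quad\text{with}\quad\dv(\theta_\fb)=\NN\fb\cdot(0)-E[\fb].
\]
By uniqueness, it is fixed by the trace along every element of $\cO$ prime to $\fb$. For $\fb$ prime to $\fN$, its values on $E[\fN]\setminus\{0\}$ are elliptic $\fN$-units of $L$.

Let $\fa\nmid6$ be a prime ideal and $\fm\neq\cO$ a squarefree ideal such that $\fN$, $\fc$, $\fa$ and $\fm$ are pairwise coprime. We write $\eta_\fm$ for the value of $\theta_\fa$ at the point $1$ of $\mathbb{C}/\fN\fm$. The following facts are classical (see \cite[Ch.~II, \S\,2]{dS}).
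\begin{itemize}
\item[(E1)] $\eta_\fm\in(\cO_{F(\fN\fm)}^\times)_p$.
\item[(E2)] The conjugates of $\eta_\fm$ over $F$ are the elements $\theta_\fa(w)$, with $E$ a CM curve and $w$ a generator of $E[\fN\fm]$. The element $\sigma_\fc\theta_\fa(w)$ is the value of $\theta_\fa$ at the image of $w$ in $E/E[\fc]$.
\item[(E3)] For each prime $\fl\nmid\fN\fc\fa\fm$, the norm of $\eta_{\fm\fl}$ to $F(\fN\fm)$ is $(1-\sigma_\fl^{-1})\eta_\fm$.
\end{itemize}

\begin{defn}\label{Sdef}
We write $\cS$ for the $\Z_p$-submodule of $K_2(\cO_L)_p$ generated by the elements
\[
\NN_{F(\fN\fm)/L}\{\sigma\eta_\fm,(\tau-1)\sigma'\eta_\fm\},
\]
with $\fa$ and $\fm$ as above, $\sigma,\sigma'\in\Gal(F(\fN\fm)/F)$ and $\tau\in\Gal(F(\fN\fm)/L)$. It is stable under $\Gal(L/F)$.
\end{defn}

\subsection{The definition of the map}

In the rest of \S\,\ref{geom} we assume $p\geq7$ and use continuous \'etale cohomology \cite{Ja}. A \emph{chain} on a CM surface $A$ is an element of $\bigoplus_DL(D)^\times\otimes\Z_p$, where $D$ runs over the irreducible curves in $A$. We write $\partial$ for the divisor map from chains to zero-cycles. For a function $g$ and a divisor $D$, we write $g|_D$ for the chain obtained by restriction, taken linearly in $D$.

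The next result is an \'etale version of the argument with trace-fixed parts in \cite[\S\,6]{SV}.

\begin{lem}\label{class}
Let $\xi$ be an invariant chain with $\partial\xi=0$. Let $Z$ be a closed curve that contains its support and is stable under $[a]$ for all $a$ prime to some positive integer. Then there is a unique invariant class $[\xi]\in H^2(A\setminus Z,\Z_p(2))$ with residue $\xi$. It is additive in $\xi$ and compatible with push-forward and pull-back along isogenies.
\end{lem}

\begin{proof}
Choose a finite set $Z_0\subset Z$ outside of which $Z$ is smooth and the functions in $\xi$ are invertible. By purity, $H^3_Z(A,\Z_p(2))$ is the kernel of the residue map $H^1(Z\setminus Z_0,\Z_p(1))\to H^0(Z_0,\Z_p)$. Hence $\xi$ defines an invariant element of the third term in the exact sequence
\[
H^2(A,\Z_p(2))\to H^2(A\setminus Z,\Z_p(2))\to H^3_Z(A,\Z_p(2))\to H^3(A,\Z_p(2)).
\]
Among the permitted integers $a$, choose a primitive root modulo $p$, and set
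\[
P(X)=\prod_{j=1}^4\frac{X-a^j}{1-a^j}\in\Z_p[X].
\]
Since $[a]_*$ acts on $H^s(A_{\overline\Q},\Z_p)$ as $a^{4-s}$, the Hochschild--Serre spectral sequence shows that $P([a]_*)$ annihilates the two outer terms. As $P(1)=1$, the class of $\xi$ lifts to the second term, and applying $P([a]_*)$ to any lift gives the unique lift that is fixed by $[a]_*$.

The remaining assertions follow from this uniqueness. Indeed, $[a]_*$ commutes with the other traces, with push-forward along isogenies, and with pull-back along isogenies of degree prime to $a$.
\end{proof}

For example, let $z_1,z_2$ be the coordinates on $A=E_1\times E_2$. The class $\theta_\fb(z_1)\cup\theta_{\fb'}(z_2)$ is invariant by the projection formula. Hence, with a suitable sign convention for residues, one has
\begin{equation}\label{symbol}
\theta_\fb(z_1)\cup\theta_{\fb'}(z_2)=\bigl[\theta_\fb(z_1)|_{\dv\theta_{\fb'}(z_2)}-\theta_{\fb'}(z_2)|_{\dv\theta_\fb(z_1)}\bigr].
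\end{equation}

For a zero-cycle $\Phi$ on $A\setminus Z$, we obtain $[\xi](\Phi)\in H^2(L,\Z_p(2))$ by restricting to the closed points of $\Phi$ and summing the corestrictions. Now suppose that $e=\partial\xi$ for an invariant chain $\xi$ whose support avoids $\Phi$. For $\gamma\in\Aut_\cO(A)$ fixing both $e$ and $\Phi$, we set
\[
\Pi(\gamma;e,\Phi)=[\gamma_*\xi-\xi](\Phi).
\]
This is independent of $\xi$, because $[\gamma_*\xi'](\Phi)=[\xi'](\Phi)$ whenever $\partial\xi'=0$. It is therefore additive in $e$ and a homomorphism in $\gamma$. If $\pi\colon A\to A'$ is an isogeny whose kernel is stable under $\gamma$, then Lemma~\ref{class} gives
\begin{equation}\label{funct}
\Pi(\gamma;\pi^*e',\Phi)=\Pi(\gamma;e',\pi_*\Phi)\quad\text{and}\quad\Pi(\gamma;e,\pi^*\Phi')=\Pi(\gamma;\pi_*e,\Phi')
\end{equation}
whenever the terms are defined.

We apply this construction to $e_\fc=\NN\fc^2\cdot(0)-A[\fc]$ and a point $y$ with annihilator $\fN$. By strong approximation, $\Aut_\cO(A)$ acts transitively on such points. We may therefore write $A=E_1\times E_2$ in such a way that both coordinates of $y$ are non-zero. The invariant chain
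\begin{equation}\label{lift}
\xi(z_1,z_2)=\NN\fc\cdot\theta_\fc(z_1)|_{E_1\times\{0\}}+\theta_\fc(z_2)|_{E_1[\fc]\times E_2}
\end{equation}
then has boundary $e_\fc$. Its support avoids $y+t$ for every torsion point $t$ whose annihilator is prime to $\fN$.

The components of $Y_1(\fN)$ correspond to the isomorphism classes of pairs $(A,y)$. The group $H_1(Y_1(\fN),\Z_p)$ is the direct sum, over these classes, of the groups $\Gamma(A,y)^{\mathrm{ab}}\otimes\Z_p$, where $\Gamma(A,y)$ is the stabiliser of $y$ in $\Aut_\cO(A)$.

\begin{defn}
The map $\cPi$ is the sum of the homomorphisms $\gamma\mapsto\Pi(\gamma;e_\fc,y)$ on the groups $\Gamma(A,y)$.
\end{defn}

\begin{rk}
The cocycle of \cite{LSSW} sends $\gamma$ to the trace-fixed element of $K_2$ of the function field of $A$ whose tame symbol is $(\gamma-1)\xi$, and is then specialised at a primitive $\fN$-torsion point. By Lemma~\ref{class}, the \'etale class of this element is $[(\gamma-1)\xi]$. The two definitions of $\cPi$ therefore agree up to sign. (In loc.\ cit.\ one works over auxiliary fields $F(\fN\cap\mathfrak f)$ and then descends to $L$. For the comparison one takes such a field of degree prime to $p$ over $L$.)
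\end{rk}

\subsection{Norms of symbols}

The following result reduces Theorem~\ref{A} to a statement about elliptic units.

\begin{prop}\label{periods}
The image of $\cPi$ contains $(\NN\fc^2-\sigma_\fc)\cS$.
\end{prop}

\begin{proof}
Fix one of the generators $s$ in Definition~\ref{Sdef}. By (E2) we may write $\sigma\eta_\fm=\theta_\fa(w_1)$ and $\sigma'\eta_\fm=\theta_\fa(w_2)$, with $w_i$ a generator of $E_i[\fN\fm]$. Set $A=E_1\times E_2$ and write $(w_1,w_2)=y+t$ with $y\in A[\fN]$ and $t=(t_1,t_2)\in A[\fm]$. We also set
\[
\alpha=\rho(\tau)\in(\cO/\fm)^\times,\qquad t'=(t_1,\alpha t_2),\qquad\vartheta=\theta_\fa(z_1)\cup\theta_\fa(z_2).
\]
The $G_L$-orbit of $y+t$ consists of the translates by $y$ of the generators of $\cO t$, and similarly for $y+t'$. M\"obius inversion therefore gives
\begin{equation}\label{moebius}
s=\sum_{\mathfrak d\mid\fm}\mu(\fm/\mathfrak d)\Delta_{\mathfrak d},\quad\text{with}\quad\Delta_{\mathfrak d}=\vartheta\bigl(y+(\cO t')[\mathfrak d]\bigr)-\vartheta\bigl(y+(\cO t)[\mathfrak d]\bigr).
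\end{equation}
We fix $\mathfrak d$ and set $C=(\cO t)[\mathfrak d]$ and $C'=(\cO t')[\mathfrak d]$.

We first express $\Delta_{\mathfrak d}$ as a period. By (\ref{symbol}) one has $\vartheta=[\xi_1-\xi_2]$, where $\xi_1$ is supported on $E_1\times E_2[\fa]$ and $\xi_2$ on $E_1[\fa]\times E_2$. Both chains have boundary $e=\dv\theta_\fa\times\dv\theta_\fa$.

By the Chinese Remainder Theorem, there are $\cO$-linear maps $b\colon E_2\to E_1$ and $b'\colon E_1\to E_2$ that vanish on $\fN\fa$-torsion and satisfy $bt_2=(\alpha^{-1}-1)t_1$ and $b't_1=(\alpha-1)t_2$. The automorphisms
\[
u(z_1,z_2)=(z_1+bz_2,z_2)\quad\text{and}\quad u'(z_1,z_2)=(z_1,z_2+b'z_1)
\]
are trivial on $A[\fN\fa]$, send $C$ to $C'$, and satisfy $u_*\xi_1=\xi_1$ and $u'_*\xi_2=\xi_2$. Hence $\gamma=u'^{-1}u$ fixes $e$ and $y+C$, and
\[
\gamma_*\xi_1-\xi_1=(u'^{-1})_*(\xi_1-\xi_2)-(\xi_1-\xi_2).
\]
It follows that $\Pi(\gamma;e,y+C)=\Delta_{\mathfrak d}$.

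We next exchange $e$ for $e_\fc$. One has $e=\sum_Bn_B\cdot B$ for certain integers $n_B$, where $B$ runs over the subgroups $0$, $E_1[\fa]\times0$, $0\times E_2[\fa]$ and $A[\fa]$. Let $\pi_B\colon A\to A/B$ and $\pi\colon A\to A/A[\fc]$ be the projections, and use a bar for the objects on $A/A[\fc]$ that are defined from the images of $w_1$ and $w_2$. Then
\[
\NN\fc^2\cdot e-\pi^*\bar e=\sum_Bn_B\bigl(\NN\fc^2\cdot B-(B+A[\fc])\bigr)=\sum_Bn_B\cdot\pi_B^*e_\fc.
\]
The isogeny $A/B\to A/(B+C)$ pushes $e_\fc$ forward to $e_\fc$ and pulls $y$ back to $y+C$. From (\ref{funct}) we therefore obtain
\[
\NN\fc^2\Delta_{\mathfrak d}-\bar\Delta_{\mathfrak d}=\sum_Bn_B\,\Pi(\gamma;e_\fc,y),
\]
where the term indexed by $B$ is computed on $A/(B+C)$. The right-hand side belongs to the image of $\cPi$. Finally, (E2) shows that replacing $\Delta_{\mathfrak d}$ by $\bar\Delta_{\mathfrak d}$ in (\ref{moebius}) gives $\sigma_\fc s$, and so the result follows by summing over $\mathfrak d$.
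\end{proof}

\section{Cup products of Kolyvagin classes}\label{arith}

\subsection{Statement of the main result}

In view of Proposition~\ref{periods}, Theorem~\ref{A} is a consequence of the following result.

\begin{thm}\label{generation}
For every $p\geq5$ one has $\cS=K_2(\cO_L)_p$.
\end{thm}

\begin{rk}
We outline the argument. A non-zero functional on $K_2(\cO_L)_p/\cS$ has a character $\varphi$, which we factor as $\chi_1\chi_2$ with both factors generic. We then twist the elliptic units by $\chi_1\Psi$ and by $\chi_2\Psi^{-1}$, where $\Psi$ is a tamely ramified deformation of the trivial character. The functional annihilates the cup product of these two classes, and the leading term of this identity gives relations between cup products of Kolyvagin classes. Finally, a suitable choice of one further prime contradicts these relations.
\end{rk}

\subsection{A bilinear form}\label{form}

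In the rest of \S\,\ref{arith} we assume that Theorem~\ref{generation} is false. We choose a simple quotient of the $\Z_p[\Gal(L/F)]$-module $K_2(\cO_L)_p/\cS$. This gives a finite field $k_0$, a character $\varphi\colon\Gal(L/F)\to k_0^\times$ and a non-zero equivariant map
\[
f\colon K_2(\cO_L)_p\to k_0(\varphi^{-1})\quad\text{with}\quad f(\cS)=0.
\]

Fix a prime $q\nmid6p(p-1)[L:F]$ such that $q\equiv3\pmod4$ and $p$ is a square modulo $q$. In particular, $-1$ is not a power of $p$ modulo $q$, and $q$ does not divide the class number $h$ of $F$. Set $k=k_0(\mu_q)$, let $\Lambda$ be its ring of Witt vectors, and set $\Lambda_M=\Lambda/p^M$. We identify $k$-valued characters with their Teichm\"uller lifts.

Generators of the ideals $v^h$, for the primes $v\mid p\fN$, are independent modulo $q$-th powers in $F(\mu_q)$. By Cebotarev's theorem, there is thus a prime $\fm_0\nmid6p\fN\fc$ with $\NN\fm_0\equiv1\pmod q$ modulo which none of them is a $q$-th power. Let $\chi_1$ be a character of order $q$ of $\Gal(F(\fm_0)/F)$. It is non-trivial on $G_v$ for every $v$ in the set $S$ of prime divisors of $p\fN\fm_0$. We set
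\[
\chi_2=\varphi\chi_1^{-1},\qquad W_{i,M}=\Lambda_M(\chi_i)(1),\qquad W_{i,M}^*=\Lambda_M(\chi_i^{-1}),
\]
and omit $M$ if $M=1$. We also fix the prime $\fa\nmid6p\fN\fc\fm_0$ in such a way that $\chi_1(\sigma_\fa)\neq1$.

If $\chi_1$ is non-trivial on $G_v$, then $H^0(G_v,W_i)$ and $H^0(G_v,W_i^*)$ vanish. If in addition $v\nmid p$, then all cohomology of $G_v$ in $W_i$ and $W_i^*$ vanishes, by local duality and the Euler characteristic formula.

For $T\subseteq\Sigma$ and a $G_\Sigma$-module $V$, we write $H^j_T(G_\Sigma,V)$ for the cohomology of the mapping fibre of
\[
C^\bullet(G_\Sigma,V)\to\bigoplus_{v\in T}C^\bullet(G_v,V).
\]
For finite $V$ with Kummer dual $V^*$, Poitou--Tate duality asserts that cup product induces a perfect pairing between $H^j_T(G_\Sigma,V)$ and $H^{3-j}_{\Sigma\setminus T}(G_\Sigma,V^*)$ (see \cite[Ch.~6]{Ne}). In particular, if $T$ contains no $p$-adic prime, then $H^3_T$ vanishes and $H^2_T$ is right exact. For such $T$, the image of the natural map
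\[
\iota\colon H^2_T(G_{L,\Sigma},\Z_p(2))\to K_2(\cO_{L,\Sigma})_p
\]
is the kernel $K_2(\cO_{L,\Sigma\setminus T})_p$ of the tame symbols above $T$.

We first take $\Sigma=S$ and $T=\{v\in S:v\nmid p\}$, and set $W=W_1\otimes_kW_2=k(\varphi)(2)$. By right exactness, corestriction identifies $H^2_T(G_S,W)$ with the $\Gal(L/F)$-coinvariants of $H^2_T(G_{L,S},\Z_p(2))\otimes k(\varphi)$. There is therefore a non-zero linear form $\lambda$ on $H^2_T(G_S,W)$ with
\begin{equation}\label{lambda}
\lambda(\cor_{L/F}(s\otimes1))=f(\iota s).
\end{equation}
By duality, $\lambda$ is represented by a cocycle $x\colon G_S\to W^*$ together with elements $t_v\in W^*$, for $v\mid p$, such that $x|_{G_v}=dt_v$. After changing the representative, we are in one of three cases.
\begin{itemize}
\item[(I)] The class of $x$ in $H^1(G_S,W^*)$ is non-zero.
\item[(II)] $x=0$, $\varphi\omega\neq1$, and $t_{v_0}\neq0$ for some $v_0\mid p$.
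\item[(III)] $x=0$, $\varphi\omega=1$, $p$ splits in $F$, and $t_{v_0}\neq0$ for exactly one $v_0\mid p$.
\end{itemize}
(If $x=0$ and $\varphi\omega=1$, then one may subtract the same constant from all $t_v$.) We write $F_x$ for the extension of $L(\mu_p)$ cut out by the restriction of $x$.

We shall need to enlarge $S$. Let $\fn$ be a squarefree product of primes outside $S$ that split completely in $F_x$, and set $S_\fn=S\cup\{\fl:\fl\mid\fn\}$. Let $\Sigma$ be either $S_\fn$ or the union of $S_\fn$ with one further prime $\fq$ for which $\chi_1(\sigma_\fq)\neq1$, and set $T=\{v\in\Sigma:v\nmid p\fn\}$.

The cocycle $x$ vanishes on $G_\fl$ for each $\fl\mid\fn$. Setting $t_\fl=0$, we thus obtain from $(x,(t_v))$ a linear form on $H^2_T(G_\Sigma,W)$, which we again denote by $\lambda$. It satisfies (\ref{lambda}) for all $s$ with $\iota s\in K_2(\cO_L)_p$. Indeed, such an $s$ has trivial residues above $\fn$ and so is inflated from the group unramified at $\fn$, and the duality pairings are compatible with change of $\Sigma$.

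Since local cohomology vanishes at $T$, one has $H^1_T(G_\Sigma,W_1)=H^1(G_\Sigma,W_1)$. We may therefore define
\[
\langle u,y\rangle=\lambda(u\cup y)\in k\quad\text{for }u\in H^1(G_\Sigma,W_1)\text{ and }y\in H^1(G_\Sigma,W_2).
\]
This value is unchanged when $\Sigma$ is enlarged in the above way.

\subsection{Auxiliary primes}

Fix $M\geq1$. We say that a squarefree ideal $\fn$, prime to $S$ and to $\fa\fc$, is \emph{$M$-admissible} if each prime $\fl\mid\fn$ has the following properties.
\begin{itemize}
\item It splits completely in $F_x(\mu_{p^M})$ and satisfies $\chi_1(\sigma_\fl)=1$. In particular, it is principal.
\item It is equipped with a character $\psi_\fl\colon G_F\to\Z/p^M$ that is unramified outside $\fl$, surjective on inertia at $\fl$, and trivial on $G_\fr$ for every other prime $\fr\mid\fn$.
\end{itemize}
For such $\fn$, let $V_\fn$ be the group of elements of $F^\times$ whose valuations at all primes not dividing $\fn$ are divisible by $p^M$. Let $F_\fn$ be the compositum of $F_x(\mu_{p^M},V_\fn^{1/p^M})$ with the fields cut out by $\chi_1$ and by the $\psi_\fr$ for $\fr\mid\fn$. It is a finite Galois extension of $F$.

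\begin{lem}\label{ceb}
Let $\fn$ be $M$-admissible.
\begin{itemize}
\item[(a)] For almost all primes $\fl$ that split completely in $F_\fn$, the ideal $\fn\fl$ is $M$-admissible.
\item[(b)] If $V$ is one of the modules $W_{i,M}$ or $W_{i,M}^*$, then restriction $H^1(F,V)\to\Hom(G_{F_\fn},V)$ is injective.
\item[(c)] Given at most four classes $c_j$ in groups $H^1(F,V)$ as in (b), there are infinitely many $\fl$ as in (a) such that each $c_j(\Fr_\fl)$ has the same order as $c_j$.
\item[(d)] If $\fn\fl$ is $M$-admissible, then there are infinitely many primes $\fq$ with $\chi_1(\sigma_\fq)\neq1$ that admit a character $\psi_\fq\colon G_F\to\Z/p^M$ which is unramified outside $\fq$, trivial on $G_\fr$ for all $\fr\mid\fn$, and such that $\psi_\fq(\Fr_\fl)$ is a unit.
\end{itemize}
\end{lem}

\begin{proof}
Consider the quotient of the id\`ele class group of $F$ by $p^M$-th powers, by $F_\fr^\times$ for all $\fr\mid\fn$, and by the local units at all primes other than a given prime $v\nmid p\fn$. The kernel of the map from $\cO_v^\times/p^M$ to this quotient is the image of $V_\fn$. Hence, if $v$ splits completely in $F(\mu_{p^M},V_\fn^{1/p^M})$, then any isomorphism $\cO_v^\times/p^M\cong\Z/p^M$ extends to a character $\psi_v$ of the quotient. This proves (a).

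For (d), let $\beta$ be a generator of $\fl$. The extension generated by a $p$-th root of $\beta$ is ramified at $\fl$, whereas $F(\mu_{p^M},V_\fn^{1/p^M})$ is not. We can therefore choose $\fq$ that splits completely in the latter field and is such that $\beta$ is not a $p$-th power modulo $\fq$. Since the degrees involved are prime to $q$, we can also require $\chi_1(\sigma_\fq)\neq1$. Artin reciprocity, applied to $\beta$, then shows that $\psi_\fq(\Fr_\fl)$ is a unit.

The group $\Gal(F_\fn/F)$ is the direct product of a group of order prime to $q$ and a group of order $q$ that has no non-zero fixed points in $V$. Thus $H^1(\Gal(F_\fn/F),V)=0$, which proves (b).

For (c), we discard the zero classes and replace each other class by a multiple of order $p$. By (b), their kernels in $G_{F_\fn}$ have index at least $p$. As $p>4$, they do not cover $G_{F_\fn}$, and Cebotarev's theorem applies.
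\end{proof}

\subsection{Derivative classes}

Let $R$ be a $\Lambda$-algebra, finite as a $\Lambda$-module, and let $\Xi\colon\Gal(F(\fN\fm)/F)\to R^\times$ be a character. We set
\[
z(\fm,\Xi)=\cor_{F(\fN\fm)/F}(\eta_\fm\otimes1)\in H^1(G_\Sigma,R(\Xi)(1)),
\]
where $\Sigma$ contains the primes dividing $p\fN\fm$. By (E3) one has
\begin{equation}\label{norm}
z(\fm\fl,\Xi)=(1-\Xi(\sigma_\fl))\,z(\fm,\Xi).
\end{equation}
We shall obtain Kolyvagin's classes as leading coefficients of these elements, in the spirit of Darmon \cite{Da}. We set $\epsilon_1=1$ and $\epsilon_2=-1$.

Let $\fn$ be $M$-admissible and let $B$ be a finite local $\Lambda_M$-algebra with residue field $k$. Let $\fm'$ be a squarefree ideal prime to $S_\fn$ and to $\fa\fc$. Let $\beta\colon\Gal(F(\fm')/F)\to B^\times$ be a residually trivial character that is trivial on $G_\fr$ for all $\fr\mid\fn$. We set
\[
R=B[X_\fr:\fr\mid\fn]/(X_\fr^3:\fr\mid\fn),\qquad\Psi=\beta\prod_{\fr\mid\fn}(1+X_\fr)^{\psi_\fr},\qquad X_\fn=\prod_{\fr\mid\fn}X_\fr.
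\]
The character $\Psi$ is well defined since $p$ is odd.

By (\ref{norm}) and admissibility, the class $z_i=z(\fm_0\fn\fm',\chi_i\Psi^{\epsilon_i})$ vanishes modulo each $X_\fr$. Since $H^0(F,W_i)=0$, the functor $N\mapsto H^1(G_\Sigma,N(\chi_i\Psi^{\epsilon_i})(1))$ on finite $R$-modules is left exact. Moreover, the intersection of the ideals $X_\fr R$ is $X_\fn R\cong R/(X_\fr^2:\fr\mid\fn)$. It follows that
\begin{equation}\label{divide}
z_i=X_\fn z_i'
\end{equation}
for a unique class $z_i'$ with coefficients in the last quotient.

We write $\kappa^i_\fn(\fm',\beta)\in H^1(G_\Sigma,B(\chi_i\beta^{\epsilon_i})(1))$ for the reduction of $z_i'$ modulo all $X_\fr$. By uniqueness, this class is functorial in $B$ and satisfies the relation (\ref{norm}) in the variable $\fm'$. Taking $B=\Lambda_M$, $\fm'=\cO$ and $\beta=1$, we obtain classes
\[
\kappa^i_\fn\in H^1(G_{S_\fn},W_{i,M})
\]
that are compatible as $M$ decreases.

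Suppose now that $\fn\fl$ is $M$-admissible, and choose $\fq$ as in Lemma~\ref{ceb}\,(d). We set
\begin{equation}\label{twovar}
a=\psi_\fq(\Fr_\fl),\quad B=\Lambda_M[X,Y]/(X,Y)^3,\quad J=(X,Y)B,\quad\beta=(1+X)^{\psi_\fl}(1+Y)^{\psi_\fq}.
\end{equation}
The variable $Y$ allows us to compare $\kappa^i_\fn$ and $\kappa^i_{\fn\fl}$ by norm relations alone. Rubin \cite[Ch.~IV]{Ru00} uses $\Z_p^d$-extensions for this purpose. The use of tamely ramified cyclic extensions with prescribed Frobenius to exploit norm relations occurs in work of Bullach, Burns, Daoud and Seo \cite[\S\,4.2]{BBDS}.

In the next result, $\ord_\fl$ denotes the valuation on $H^1(G_\fl,W_{i,M})=F_\fl^\times\otimes\Lambda_M$.

\begin{lem}\label{kolyvagin}
Let $\fn$ and $\fn\fl$ be $M$-admissible, and let $i\in\{1,2\}$.
\begin{itemize}
\item[(a)] One has $\psi_\fr\cup\kappa^i_\fn=0$ for every $\fr\mid\fn$.
\item[(b)] The class $w_i=\kappa^i_\fn(\fl\fq,\beta)$ comes from a class with coefficients in $J$, whose reduction modulo $J^2$ is
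\[
(1-\chi_i(\sigma_\fq))\,(\kappa^i_{\fn\fl}X-\epsilon_ia\kappa^i_\fn Y).
\]
\item[(c)] The elements $\ord_\fl(\kappa^i_{\fn\fl})$ and $\kappa^i_\fn(\Fr_\fl)$ have the same order.
\end{itemize}
\end{lem}

\begin{proof}
By (\ref{divide}), the class $\kappa^i_\fn$ lifts to a class with coefficients in $\Lambda_M[X_\fr]/(X_\fr^2)$. The obstruction to such a lift is $\pm\psi_\fr\cup\kappa^i_\fn$, and this proves (a).

Modulo $Y$, the character $\beta$ is unramified at $\fq$. Relation (\ref{norm}) at $\fq$ and the definition of $\kappa^i_{\fn\fl}$ then show that $w_i$ reduces to $(1-\chi_i(\sigma_\fq))\kappa^i_{\fn\fl}X$ modulo $(X^2,Y)$. Modulo $X$, the character $\beta$ is unramified at $\fl$, and the Euler factor at $\fl$ is $1-(1+Y)^{\epsilon_ia}$. Hence $w_i$ reduces to $-\epsilon_ia(1-\chi_i(\sigma_\fq))\kappa^i_\fn Y$ modulo $(X,Y^2)$. Together with left exactness, this proves (b).

The class displayed in (b) is annihilated by the connecting map of $0\to J^2\to J\to J/J^2\to0$, which is cup product with $\pm(\psi_\fl X+\psi_\fq Y)$. Since $1-\chi_i(\sigma_\fq)$ is a unit, the coefficient of $XY$ gives
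\[
\psi_\fq\cup\kappa^i_{\fn\fl}=\epsilon_ia\,\psi_\fl\cup\kappa^i_\fn.
\]
The invariant at $\fl$ of the left-hand side is $a\ord_\fl(\kappa^i_{\fn\fl})$. On the right-hand side, $\kappa^i_\fn$ is unramified at $\fl$, and cup product with $\psi_\fl$ is injective on $\cO_\fl^\times\otimes\Lambda_M$. As $a$ is a unit, this proves (c).
\end{proof}

The next result is the only place at which we use that $f(\cS)=0$.

\begin{prop}\label{relations}
Take $M=1$. If $\fn\fl$ is $1$-admissible, then
\[
\langle\kappa^1_\fn,\kappa^2_\fn\rangle=0\quad\text{and}\quad\langle\kappa^1_{\fn\fl},\kappa^2_\fn\rangle=\langle\kappa^1_\fn,\kappa^2_{\fn\fl}\rangle.
\]
\end{prop}

\begin{proof}
We use the data (\ref{twovar}) and set $\fm=\fm_0\fn\fl\fq$, $L'=F(\fN\fm)$ and $\Sigma=S_{\fn\fl}\cup\{\fq\}$, with $T$ as in \S\,\ref{form}. Let $e_i\in\Lambda[\Gal(L'/F)]$ be the idempotent of the character $\chi_i^{-1}$ of the prime-to-$p$ part of $\Gal(L'/F)$. Then $z_i=\cor_{L'/F}(e_i\eta_\fm\otimes1)$.

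By Shapiro's lemma and the vanishing of local cohomology at $T$, the class $e_1\eta_\fm$ has a unique lift $\tilde\eta\in e_1H^1_T(G_{L',\Sigma},\Lambda(1))$. As $\chi_1\Psi\cdot\chi_2\Psi^{-1}=\varphi$, the projection formula gives an equality
\[
z_1\cup z_2=\sum_{\sigma\in\Gal(L'/F)}(\chi_2\Psi^{-1})(\sigma)\cor_{L/F}(s_\sigma\otimes1),\quad\text{with}\quad s_\sigma=\cor_{L'/L}(\tilde\eta\cup\sigma e_2\eta_\fm),
\]
in $H^2_T(G_\Sigma,W)\otimes_kR$.

Since $\chi_2$ is ramified at $\fm_0$, there is an element $\tau\in\Gal(L'/L)$ of $q$-power order with $\chi_2(\tau)\neq1$. Then $e_2$ is a unit multiple of $(\tau-1)e_2$. Hence $\iota s_\sigma=\NN_{L'/L}\{e_1\eta_\fm,\sigma e_2\eta_\fm\}$ belongs to $\cS\otimes_{\Z_p}\Lambda$, and (\ref{lambda}) implies that $\lambda(z_1\cup z_2)=0$ in $R$.

On the other hand, (\ref{divide}) and the relations $X_\fr^3=0$ give $z_1\cup z_2=X_\fn^2(w_1\cup w_2)$. Since $J^3=0$, Lemma~\ref{kolyvagin}\,(b) now shows that
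\[
\langle\kappa^1_{\fn\fl}X-a\kappa^1_\fn Y,\ \kappa^2_{\fn\fl}X+a\kappa^2_\fn Y\rangle=0\quad\text{in }J^2.
\]
The coefficients of $Y^2$ and $XY$ give the two claimed equalities.
\end{proof}

\subsection{Non-vanishing of derivative classes}

We shall use the following result of Rubin (\cite[Th.~3.3]{Ru91} and \cite{Ru94}; see also \cite{OV}).

\begin{thm}[Rubin]\label{rubin}
Let $K/F$ be a finite abelian extension with $p\nmid|\cO^\times|\cdot[K:F]$, and let $\chi$ be a non-trivial $p$-adic character of $\Gal(K/F)$. Then the $\chi$-components of the $p$-parts of the class group of $K$, and of the quotient of $\cO_K^\times$ by the elliptic units, have the same order.
\end{thm}

For a $1$-admissible ideal $\fn$ we set
\[
\Sel^i_\fn=\{u\in H^1(G_{S_\fn},W_i):\inv_\fr(\psi_\fr\cup u)=0\text{ for all }\fr\mid\fn\}.
\]
We call $\fn$ \emph{good} if, with $M=1$, both $\kappa^1_\fn$ and $\kappa^2_\fn$ are non-zero. The proof of the next result adapts standard arguments of Kolyvagin and of Mazur and Rubin \cite{MR}.

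\begin{prop}\label{good}
\begin{itemize}
\item[(a)] There exists a good ideal.
\item[(b)] If $\fn$ is good, then $\Sel^i_\fn=k\cdot\kappa^i_\fn$ for $i=1,2$.
\item[(c)] For each $v\mid p$ there is a good ideal $\fn$ such that $\kappa^2_\fn$ has non-zero image in $H^1(G_v,W_2)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $K_i$ be the field cut out by $\chi_i$, and let $h_i$ be the $\Lambda$-length of the $\chi_i^{-1}$-component of $\mathrm{Cl}(K_i)\otimes\Lambda$. The character $\chi_i$ is ramified at $\fm_0$ and non-trivial on $G_v$ for all $v\in S$. By Kummer theory, $H^1(G_S,\Lambda(\chi_i)(1))$ is therefore the $\chi_i^{-1}$-component of $\cO_{K_i}^\times\otimes\Lambda$, and is free of rank one.

The element $\NN\fa-\chi_i(\sigma_\fa)^{-1}$ is a unit, as is $1-\chi_i(\sigma_v)$ for each $v\in S$ at which $\chi_i$ is unramified. Hence $z(\fm_0,\chi_i)$ generates the corresponding component of the elliptic units. By Theorem~\ref{rubin}, it is $p^{h_i}$ times a basis.

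Fix $M>2\max(h_1,h_2)$. For $M$-admissible $\fn$, write the order of $\kappa^i_\fn$ as $p^{M-j_i(\fn)}$. Let $Z_i(\fn)$ be the group of classes in $H^1(G_{S_\fn},W^*_{i,M})$ that are trivial at every prime in $S_\fn$. By class field theory, $Z_i(\cO)$ has length $h_i$. Thus the inequality
\begin{equation}\label{ineq}
j_i(\fn)\leq\operatorname{length}_\Lambda Z_i(\fn)\quad\text{for }i=1,2
\end{equation}
holds for $\fn=\cO$.

Assume (\ref{ineq}) for some $\fn$. By Lemma~\ref{ceb}\,(c) we can choose $\fl$ such that each $\kappa^i_\fn(\Fr_\fl)$ has the same order as $\kappa^i_\fn$, and such that evaluation at $\Fr_\fl$ is non-zero on each non-zero $Z_i(\fn)$. The kernel of this evaluation is $Z_i(\fn\fl)$.

Set $j=j_i(\fn)$ and $j'=j_i(\fn\fl)$. By Lemma~\ref{kolyvagin}\,(c) one has $j'\leq j$, and $\kappa^i_{\fn\fl}$ is the image of a class $u\in H^1(G_{S_{\fn\fl}},W_{i,M-j'})$ for which $\ord_\fl(u)$ is $p^{j-j'}$ times a unit.

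Since $h_i\leq M-j'$, each $c\in Z_i(\fn)$ comes from a class with coefficients in $W^*_{i,M-j'}$. This class is still trivial at the primes in $S_\fn$, because the local invariants of $W^*_{i,M}$ vanish at $S$ and the local action is trivial at $\fn$. Summing the local invariants of $c\cup u$, we obtain $p^{j-j'}c(\Fr_\fl)=0$. Hence $Z_i(\fn)/Z_i(\fn\fl)$ has length at most $j-j'$, and (\ref{ineq}) holds for $\fn\fl$.

After finitely many steps both groups $Z_i(\fn)$ vanish. Both classes $\kappa^i_\fn$ then have order $p^M$, and so have non-zero reduction modulo $p$. This proves (a).

From now on we take $M=1$. The Selmer group dual to $\Sel^i_\fn$ consists of the classes in $H^1(G_{S_\fn},W_i^*)$ that are trivial at $S$ and belong to $k\cdot\psi_\fr$ at each $\fr\mid\fn$. By the Greenberg--Wiles formula \cite[Th.~8.7.9]{NSW}, its dimension is $\dim_k\Sel^i_\fn-1$. Indeed, the $p$-adic primes contribute $2$ to that formula, the infinite place contributes $-1$, and all other terms vanish.

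Suppose that the dual Selmer group contains a class $c\neq0$. Choose $\fl$ with $c(\Fr_\fl)\neq0$ and $\kappa^i_\fn(\Fr_\fl)\neq0$. By Lemma~\ref{kolyvagin}\,(a) and (c), the class $c\cup\kappa^i_{\fn\fl}$ has a non-zero invariant at $\fl$ and at no other prime, which is impossible. Hence $\Sel^i_\fn$ has dimension one. As it contains $\kappa^i_\fn$, this proves (b).

For (c), let $\fn$ be good and suppose that $\kappa^2_\fn$ is trivial at $v$. Imposing triviality at $v$ then does not change $\Sel^2_\fn$. By the same formula, there is a non-zero $c\in H^1(G_{S_\fn},W_2^*)$ that satisfies the dual conditions at all primes other than $v$. Choose $\fl$ such that $c$, $\kappa^1_\fn$ and $\kappa^2_\fn$ are all non-zero on $\Fr_\fl$. Then $\fn\fl$ is good, and
\[
\inv_v(c\cup\kappa^2_{\fn\fl})=-\inv_\fl(c\cup\kappa^2_{\fn\fl})\neq0.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{generation}}

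We take $M=1$, fix a good ideal $\fn$ and set $y=\kappa^2_\fn$. In cases (II) and (III) we use Proposition~\ref{good}\,(c) to arrange that $y$ is non-trivial at $v_0$. We shall find a prime $\fl$ for which the second equality of Proposition~\ref{relations} fails.

We first compute its left-hand side. Up to sign, $\langle u,y\rangle$ is the Poitou--Tate pairing of $u$ with the class
\[
c=(x\cup y,(t_v\cup y)_{v\mid p\fn})\in H^2_{S_\fn\setminus T}(G_{S_\fn},W_1^*).
\]
By Propositions~\ref{relations} and \ref{good}\,(b), the form $\langle\,\cdot\,,y\rangle$ vanishes on $\Sel^1_\fn$. It is thus a linear combination of the forms $u\mapsto\inv_\fr(\psi_\fr\cup u)$ for $\fr\mid\fn$.

As the pairing is perfect, $c$ is the boundary of a family of local classes that are zero at $p$ and belong to $k\cdot\psi_\fr$ at each $\fr\mid\fn$. Explicitly, there is a cochain $\varepsilon\colon G_{S_\fn}\to W_1^*$ with
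\[
d\varepsilon=x\cup y
\]
such that the class of $t_v\cup y-\varepsilon|_{G_v}$ vanishes for $v\mid p$ and belongs to $k\cdot\psi_v$ for $v\mid\fn$.

If $\fn\fl$ is $1$-admissible, then the corresponding class for $S_{\fn\fl}$ is the boundary of the same local classes together with the unramified class $-\varepsilon|_{G_\fl}$. By Lemma~\ref{kolyvagin}\,(a), only the last of these can pair non-trivially with $\kappa^1_{\fn\fl}$, and so
\begin{equation}\label{formula}
\langle\kappa^1_{\fn\fl},y\rangle=\pm\,\varepsilon(\Fr_\fl)\cdot\ord_\fl(\kappa^1_{\fn\fl}).
\end{equation}
In view of (\ref{formula}) and Lemma~\ref{kolyvagin}\,(c), it is enough to find $\fl$ as in Lemma~\ref{ceb}\,(a) with
\begin{equation}\label{goal}
\varepsilon(\Fr_\fl)\neq0,\qquad\kappa^1_\fn(\Fr_\fl)\neq0,\qquad\langle\kappa^1_\fn,\kappa^2_{\fn\fl}\rangle=0.
\end{equation}
We note that, in cases (II) and (III), the cochain $\varepsilon$ is a cocycle. Its class is non-zero, since its localisation at $v_0$ is $t_{v_0}\cup y$.

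In case (III), the form $\langle\,\cdot\,,\cdot\,\rangle$ is a non-zero multiple of the local Tate pairing between the one-dimensional spaces $H^1(G_{v_0},W_1)$ and $H^1(G_{v_0},W_2)$. Since $\langle\kappa^1_\fn,y\rangle=0$, the class $\kappa^1_\fn$ is trivial at $v_0$. The third condition in (\ref{goal}) therefore holds for every $\fl$, and Lemma~\ref{ceb}\,(c) provides the first two.

In cases (I) and (II), let $H$ be the kernel of $y$ on $G_{F_\fn}$. Both $\kappa^1_\fn$ and $\varepsilon$ restrict to homomorphisms on $H$, and we claim that these are non-zero.

If $\kappa^1_\fn$ vanished on $H$, then the non-zero $\mathbb F_p[G_F]$-module $\kappa^1_\fn(G_{F_\fn})$ would be a quotient of $y(G_{F_\fn})$. Choose $g\in G_F$ with $\varphi(g)=\omega(g)=1$ and $\zeta=\chi_1(g)\neq1$. The eigenvalues of $g$ on these two modules are the conjugates over $\mathbb F_p$ of $\zeta$ and of $\zeta^{-1}$, respectively. This is a contradiction, since $-1$ is not a power of $p$ modulo $q$.

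In case (II), a similar argument applies to $\varepsilon$. Indeed, if $\chi_1(g)=1$ and $(\varphi\omega)(g)\neq1$, then $g-1$ annihilates the non-zero module $\varepsilon(G_{F_\fn})$ and acts invertibly on $y(G_{F_\fn})$.

In case (I), let $F'$ be the field cut out by $\varphi$, $\omega$ and $\chi_1$. As $[F':F]$ is prime to $p$, there is $g\in G_{F'}$ with $x(g)\neq0$. By Lemma~\ref{ceb}\,(b), there is $g'\in G_{F_\fn}$ with $y(g')\neq0$, and one has $x(g')=0$. Since $M=1$, the extension $F_\fn/F'$ is abelian, and so the commutator $[g,g']$ belongs to $H$. The identity $d\varepsilon=x\cup y$ on $G_{F'}$ now gives
\[
\varepsilon([g,g'])=x(g')y(g)-x(g)y(g')\neq0.
\]
This proves the claim.

A group is not the union of two proper subgroups. By Cebotarev's theorem, we can therefore choose $\fl$ such that $\Fr_\fl$ belongs to $H$ and satisfies the first two conditions in (\ref{goal}). Since $y(\Fr_\fl)=0$, Lemma~\ref{kolyvagin} shows that $\kappa^2_{\fn\fl}$ is unramified at $\fl$ and belongs to $\Sel^2_\fn=k\cdot y$. The third condition then follows from $\langle\kappa^1_\fn,y\rangle=0$.

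This contradiction proves Theorem~\ref{generation}, and hence also Theorem~\ref{A}.\qed

\section{Euclidean fields}\label{euclid}

We now assume the hypotheses of Theorem~\ref{B}. There is then a single CM curve $E$, and we set $A=E^2$. We fix $\alpha$ with $\cO=\Z[\alpha]$ and $\NN\alpha\leq3$, taking $\NN\alpha$ as small as possible.

In case (i), let $c$ be a rational integer that is congruent to $1$ modulo $\fN$ and is a primitive root modulo $p$. In case (ii), let $c\in\cO$ be congruent to $1$ modulo $\fN$ and to $2$ modulo $\bar\fp$. We take $\fc=(c)$ and $\theta=\theta_\fc$. In both cases $\sigma_\fc$ is trivial on $L$ and $\NN c^2-1$ is a $p$-adic unit.

By Theorem~\ref{A}, it is therefore enough to show that the image of $\cPi$ is contained in the $\Z_p$-module $\mathcal C$ generated by the symbols $\{\theta(y_1),\theta(y_2)\}$ with $y_1,y_2\in E[\fN]\setminus\{0\}$.

\subsection{Unipotent periods}

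For $\beta\in c\cO$ we consider the invariant chain
\[
D_\beta=\theta(z_2)|_{\{z_1=\beta z_2\}}-\theta(z_2)|_{\{z_1=0\}}.
\]
Its boundary is zero, since $\beta$ annihilates $E[c]$. Writing $s_\beta(z_1,z_2)=(z_1+\beta z_2,z_2)$, one has, for non-zero $a\in\cO$,
\begin{align}
D_{\beta+\beta'}&=D_\beta+(s_\beta)_*D_{\beta'},\label{D1}\\
(1,a)_*D_{a\beta}&=D_\beta\quad\text{if $a$ is prime to $c$},\label{D2}\\
\NN a\cdot[D_\beta]-(a,1)^*[D_{a\beta}]&=\bigl(\theta_{(a)}(z_1)-\theta_{(a)}(z_1-\beta z_2)\bigr)\cup\theta(z_2).\label{D3}
\end{align}
The first two identities are immediate. The third follows from (\ref{symbol}), because the residues of the two cup products along $E\times E[c]$ cancel.

\begin{lem}\label{unipotent}
Let $y_1,y_2\in E[\fN]\setminus\{0\}$ and $\beta\in c\cO$ satisfy $y_1\neq\beta y_2$.
\begin{itemize}
\item[(a)] If $\beta y_2=0$, then $[D_\beta](y_1,y_2)=0$.
\item[(b)] In general, $[D_\beta](y_1,y_2)\in\mathcal C$.
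\end{itemize}
\end{lem}

\begin{proof}
Let $w_1\neq0$ and $w_2\notin E[c]$ be torsion points. We take values over any field over which the points concerned are rational. By (\ref{D1}), the value $[D_{\beta'}](w_1,w_2)$ is additive in those $\beta'\in c\cO$ that annihilate $w_2$. For such $\beta'$, the identity (\ref{D3}) gives
\begin{equation}\label{scale}
[D_{a\beta'}](aw_1,w_2)=\NN a\cdot[D_{\beta'}](w_1,w_2)\quad\text{if }aw_1\neq0.
\end{equation}
In case (i), claim (a) follows on taking $a=c$, since $c^2-c$ is a $p$-adic unit.

In case (ii), we may assume $\beta\neq0$. We write $\fp=(\pi)$ and fix $r\geq1$. Choose $y_1',y_1''\in E[\fp^\infty]$ with $\pi^ry_1'=\bar\pi^ry_1''=y_1$. For large $m$, both points are rational over $L(w)$ for every $w$ with $\pi^mw=y_2$. By (\ref{D2}), the value $[D_\beta](y_1,y_2)$ is a sum of norms of values $[D_{\pi^m\beta}](y_1,w)$ for such $w$.

Write $\pi^m\beta=\pi^r\beta_1+\bar\pi^r\beta_2$ with $\beta_1,\beta_2\in\pi^m\beta\cO$. Then (\ref{scale}) gives
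\[
[D_{\pi^m\beta}](y_1,w)=p^r\bigl([D_{\beta_1}](y_1',w)+[D_{\beta_2}](y_1'',w)\bigr)\quad\text{in }H^2(L(w),\Z_p(2)).
\]
By additivity, the term in brackets is an integral combination of the values at $(y_1',w)$ and $(y_1'',w)$ of the classes $[D_{\beta'}]$ with $\beta'\in\{\pi^m\beta,\pi^m\beta\alpha\}$.

Let $\Sigma$ consist of the primes of $L$ that divide $6p\NN\beta$ or at which $E$ has bad reduction. This set is independent of $r$ and $m$. Over $\cO_{L,\Sigma}$, the support of $D_{\beta'}$ is smooth outside the finite \'etale scheme $\{0\}\times E[\beta']$. The function $\theta$ is invertible there, because invariance forces its vertical divisor to vanish.

By relative purity, the proof of Lemma~\ref{class} therefore applies over $\cO_{L,\Sigma}$. Moreover, the above points extend to sections that are disjoint from the support, as $y_1'$ and $y_1''$ are non-zero points of $p$-power order. The term in brackets thus belongs to $K_2(\cO_{L(w),\Sigma})_p$. It follows that $[D_\beta](y_1,y_2)\in p^rK_2(\cO_{L,\Sigma})_p$ for every $r$. Since $K_2(\cO_{L,\Sigma})_p$ is finite, this proves (a).

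To prove (b), we note that (\ref{D1}) and (a) give
\[
[D_{c\beta}](y_1,y_2)=[D_\beta](y_1,y_2)+[D_{(c-1)\beta}](y_1-\beta y_2,y_2)=[D_\beta](y_1,y_2).
\]
As $cy_1=y_1$, the identity (\ref{D3}) with $a=c$ now reads
\[
(\NN c-1)[D_\beta](y_1,y_2)=\{\theta(y_1),\theta(y_2)\}-\{\theta(y_1-\beta y_2),\theta(y_2)\},
\]
and $\NN c-1$ is a $p$-adic unit.
\end{proof}

\subsection{The proof of Theorem~\ref{B}}

Fix $y\in A$ with annihilator $\fN$. Consider the graph whose vertices are the primitive elements of $\Hom_\cO(A,E)\cong\cO^2$, taken modulo $\cO^\times$, and whose edges are the bases. It is connected, by the Euclidean algorithm. We call a vertex $z$ \emph{bad} if $z(y)=0$, and claim that the graph remains connected after the bad vertices are removed.

No two bad vertices are adjacent. Let $z$ be bad and let $z'$ be a neighbour of it. Then the neighbours of $z$ are the vertices $z'+bz$ with $b\in\cO$, and a vertex $rz+sz'$ is bad only if $s\in\fN$. Since $z'$ and $z'+z$ are adjacent, it suffices to join $z'$ to $z'+\alpha z$ without meeting a bad vertex.

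Our hypothesis on $\fN$ implies $2\notin\fN$. We may also assume $\bar\alpha\notin\fN$. This is automatic if $\NN\alpha\leq2$, and for $\NN\alpha=3$ it holds after possibly exchanging the coprime elements $\alpha$ and $\bar\alpha$. In the coordinates $(r,s)$ one can then use the paths
\begin{align*}
&(0,1),\ (\alpha,1)&&\text{if }\NN\alpha=1,\\
&(0,1),\ (1,\bar\alpha),\ (\alpha,1)&&\text{if }\NN\alpha=2,\\
&(0,1),\ (1,\bar\alpha),\ (\alpha,2),\ (2,\bar\alpha),\ (\alpha,1)&&\text{if }\NN\alpha=3.
\end{align*}
This proves the claim.

Each ordered basis $(z_1,z_2)$ with no bad member gives a chain $\xi(z_1,z_2)$ as in (\ref{lift}), which is unchanged when either $z_i$ is multiplied by a unit. The group $\Gamma(A,y)$ permutes these chains. It therefore suffices to show that $[\xi'-\xi](y)\in\mathcal C$ for any two of them.

By connectedness, we need only consider the following two moves, in which we set $y_i=z_i(y)$. For the exchange of $z_1$ and $z_2$, the formula (\ref{symbol}) gives
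\[
[\xi(z_1,z_2)-\xi(z_2,z_1)](y)=\{\theta(y_1),\theta(y_2)\}\in\mathcal C.
\]
For the replacement of $z_1$ by a vertex $z_1-bz_2$ that is not bad, one has
\[
\xi(z_1-bz_2,z_2)-\xi(z_1,z_2)=(c,1)^*D_{cb}.
\]
The associated class has value $[D_{cb}](y_1,y_2)$ at $y$, and this belongs to $\mathcal C$ by Lemma~\ref{unipotent}\,(b). Theorem~\ref{B} is therefore proved.\qed

\end{document}
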